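\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\HH{{\mathbb H}}
\def\Qb{{\overline{\mathbb Q}}}
\def\E{{\mathcal E}}
\def\OO{{\mathcal O}}
\def\CC{{\mathcal C}}
\def\QQ{{\mathcal Q}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\Gal{\operatorname{Gal}}
\def\Fr{\operatorname{Fr}}
\def\tr{\operatorname{tr}}
\def\Pic{\operatorname{Pic}}
\def\Li{\operatorname{Li}}
\let\la\lambda
\let\Ga\Gamma
\let\ga\gamma
\let\Om\Omega
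\let\si\sigma
\let\eps\varepsilon

\begin{document}

\title[Distribution of supersingular invariants modulo $p$]
{Distribution of supersingular invariants\\ modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the generalized Riemann hypothesis, we prove for almost all primes $p$
a Chebotarev theorem for the supersingular points in an arbitrary fixed covering of the $j$-line.
\end{abstract}

\maketitle

{\it Keywords}: supersingular elliptic curves; noncongruence coverings; Chebotarev theorem;
complex multiplication.

{\it 2020 Mathematics Subject Classification}: 11G20 (11G15, 11G18, 11R45)

{\small\tableofcontents}

\section{Introduction}

Supersingular elliptic curves in characteristic $p$ were classified by M.\,Deuring \cite{De}.
There are $p/12+O(1)$ of them, and their $j$-invariants form a subset $S_p\subset\FF_{p^2}$.
For odd $p$, the curve $y^2=x(x-1)(x-\la)$ is supersingular exactly when $\la$ is a root of
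\[
\mathcal H_p(\la)=\sum_{i=0}^{(p-1)/2}\binom{(p-1)/2}{i}^2\la^i .
\]
J.\,Igusa \cite{Ig} noticed that this polynomial solves a hypergeometric equation modulo $p$
and deduced that its roots are simple. The roots lie in $\FF_{p^2}$ and are far from arbitrary there.
For instance, $-\la$ is always an eighth power, see \cite{AT1}. Facts of this kind reflect the complete
splitting of supersingular points in modular curves. Y.\,Ihara \cite{Ih} proved a converse:
a covering of the $\la$-line over $\FF_{p^2}$, tame at $0,1,\infty$ and unramified elsewhere,
is modular if all supersingular points split in it completely.

This leaves the question of how the supersingular points decompose in the other coverings.
How many roots of $\mathcal H_p$ are cubes? For how many of them is $\la+3$ a square?
Weil's estimate over $\FF_{p^2}$ does not help, since its error term $O(p)$ is as large as the set $S_p$.
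The known equidistribution theorems for reductions of CM points \cite{Mi,EOY,JK} and for
endomorphism lattices \cite{Ph} do not concern the position of $S_p$ in the field $\FF_{p^2}$.
As far as we know, no asymptotic formula has been obtained for any non-modular covering,
even conditionally or on average over $p$.

We answer this question for every covering defined over $\Q$ and all primes outside a sparse set,
assuming the generalized Riemann hypothesis for Dedekind zeta functions (GRH).
The answer for every large prime, and the answer without GRH, remain open.

The proof passes from ordinary curves to supersingular ones through characteristic zero.
A CM point has ordinary reduction at split primes. There Weil's estimate applies, and it shows that
the Galois groups of the fibers over almost all CM points are large. The same point has supersingular
reduction at inert primes. CM points of degree about $p^{2/5}$ already cover $S_p$ evenly,
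and this degree is small enough for the effective Chebotarev theorem.

We begin with power residues, where the result is easiest to state.

\subsection{Case of power residues}

Let $F_n$ be the function field over $\Qb$ of the modular curve $Y(n)=\Ga(n)\backslash\HH$,
and let $F=\bigcup_n F_n$. The field $F$ is Galois over $\Q(j)$ and contains the Legendre function $\la$.

\begin{thm}
\label{thm res}
Assume GRH. Let $r$ be a prime and let $f\in\Q(\la)$ not be an $r$-th power in $F$.
Then there is $\delta>0$ such that
\[
\#\{\la\in\FF_{p^2}\ |\ \mathcal H_p(\la)=0,\ f(\la)\in(\FF_{p^2}^\times)^r\}=\frac p{2r}+O(p^{1-\delta})
\]
for all primes $p\le P$ with $r\mid p^2-1$, apart from $O(P^{1-\delta})$ exceptions.
\end{thm}

\begin{exmp}
For odd $r$ the function $\la^{1/r}$ is not in $F$, since it is holomorphic on $\HH$ and its Fourier
coefficients have unbounded denominators. Hence, under GRH and for almost all $p$, asymptotically one third
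of the roots of $\mathcal H_p$ are cubes.
\end{exmp}

\begin{exmp}
The map $\la:\HH\to\C-\{0,1\}$ is unramified, so $\la+3$ is not a square in $F$.
For $\la\ne0,1,-3$ consider the curve of genus $3$
\[
x^4+y^4+z^4=(\la+1)(x^2y^2+y^2z^2+z^2x^2).
\]
Its Jacobian is isogenous to the cube of the curve $(\la+3)y^2=x(x-1)(x-\la)$, see \cite{AT2}.
If $\mathcal H_p(\la)=0$, then by \cite[Section 2]{AT1} the quartic has
$p^2+1-6(-1)^{(p-1)/2}\chi(\la+3)\,p$ points over $\FF_{p^2}$, where $\chi$ is the quadratic character.
Hence, under GRH and for almost all $p$, asymptotically half of these curves attain the upper
Weil bound and half attain the lower one.
\end{exmp}

\subsection{Case of arbitrary coverings}
\label{sec cov}

Let $\E/\Q(j)$ be a finite Galois extension. Denote
\[
A=\Gal(\E/\Q(j)),\qquad G=\Gal(\E/\E\cap F)=\Gal(\E F/F).
\]
The subgroup $G$ is normal in $A$. Choose a nonzero $b\in\Z[j]$, divisible by $6j(j-1728)$, such that
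the normalization $W$ of $U=\operatorname{Spec}\Z[j,1/b]$ in $\E$ is finite \'etale over $U$.
For $u\in\FF_{p^2}$ with $b(u)\ne0$, the $p^2$-th power map acts on the fiber of $W$ over $u$
and defines a conjugacy class $\Fr_u\subset A$.

If $u\in S_p$, then a curve over $\FF_{p^2}$ with invariant $u\neq 0,1728$ has Frobenius endomorphism $\pm p$,
which acts on torsion points as a scalar. Therefore the image of $\Fr_u$ in $A/G$ is the same
conjugacy class for all such $u$. Let $a_pG$ be an element of that class.
Our main result says that there is no other constraint.

\begin{thm}
\label{thm cheb}
Assume GRH. There is $\delta>0$ such that for all primes $p\le P$, apart from $O(P^{1-\delta})$ exceptions,
and for every conjugacy class $\Om\subset A$, we have
\[
\#\{u\in S_p\ |\ b(u)\ne0,\ \Fr_u=\Om\}=\frac{|\Om\cap a_pG|}{|G|}\cdot\frac p{12}+O(p^{1-\delta}).
\]
\end{thm}

In particular, if $\E\cap F=\Q(j)$, then the proportion is $|\Om|/|A|$.

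Both theorems follow from an estimate of character sums. Let $V\neq 0$ be a finite-dimensional complex
representation of $A$. For $u\in\FF_{p^2}$ put $t(u)=\tr(\Fr_u|V)$ if $b(u)\ne0$, and $t(u)=0$ otherwise.

\begin{thm}
\label{thm main}
Assume GRH. If $V^G=0$, then there is $\delta>0$ such that
\begin{equation}
\label{main}
\sum_{p\le P}\ \frac1p\,\Big|\sum_{u\in S_p}t(u)\Big|=O(P^{1-2\delta}).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm res} and \ref{thm cheb}]
By \eqref{main}, the inner sum has absolute value at most $p^{1-\delta}$ for all but $O(P^{1-\delta})$ primes $p\le P$.

The function $a\mapsto|\Om\cap aG|/|G|$ is the orthogonal projection of the characteristic function of $\Om$
to the span of the characters of $A/G$. The difference of these two functions is a linear combination
of characters of irreducible representations with $V^G=0$. This gives Theorem \ref{thm cheb}.

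For Theorem \ref{thm res}, let $\E$ be the Galois closure of $\Q(\la,f^{1/r})$ over $\Q(j)$.
The group $A$ permutes the $6r$ embeddings of this field and the $6$ embeddings of $\Q(\la)$.
Let $V$ be the kernel of the resulting map $\C^{6r}\to\C^6$. The polynomial $y^r-f$ and its conjugates
are irreducible over $F$. So $G$ has six orbits on the first set, and $V^G=0$.
The sum of $t(u)$ over $S_p$ equals $r$ times the required number minus $(p-1)/2$, up to $O(1)$.
\end{proof}

\subsection{Plan of the paper}

In Section \ref{2} we show that the Hecke translates of $W$ are independent and count points on their
fiber products. In Section \ref{3} we study the fibers of $W$ over CM points. This is the only place
where GRH is used. In Section \ref{4} we compare CM points with supersingular points and prove
Theorem \ref{thm main}.

The letter $\eps$ denotes an arbitrarily small positive number. The constants in $O$ and $\ll$ may depend on
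$\E$, $b$, $V$, $\eps$ and on the number $\eta$ of Section \ref{sec split}.

\section{Hecke translates of a covering}
\label{2}

\subsection{Two translates}

For a positive integer $d$ let $\alpha_d$ be the automorphism $f(\tau)\mapsto f(d\tau)$ of $F$.
If $M$ is a finite Galois extension of $F$ inside a fixed algebraic closure, then so is $\alpha_dM$, and it does
not depend on the extension of $\alpha_d$ to the closure. We say that $M$ {\it has level} $n$ if
$M=M_0F$, where $M_0/F_n$ is Galois of degree $[M:F]$.

\begin{thm}
\label{thm two}
Let $M$ have level $n\ge3$, and let $q$ be a prime not dividing $n[M:F]$. Then $M\cap\alpha_qM=F$.
\end{thm}

\begin{rem}
The use of an amalgam and of the congruence subgroup property below is due to Ihara \cite{Ih} and
Serre, see \cite{Th,Be}. Our two coverings are compared only over $F$, so we also have to remove a
central character.
\end{rem}

\begin{proof}
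Put $a=\operatorname{diag}(q,1)$ and
\[
\Ga_1=\Ga(n),\qquad\Ga_2=a^{-1}\Ga(n)a,\qquad\Ga_{12}=\Ga_1\cap\Ga_2=\Ga(n)\cap\Ga_0(q).
\]
Let $\Ga$ be the principal congruence subgroup of level $n$ in $SL_2(\Z[1/q])$. We use two facts.
The group $\Ga$ is the amalgam of $\Ga_1$ and $\Ga_2$ over $\Ga_{12}$, see \cite[II.1.4]{S2}.
Every subgroup of finite index in $SL_2(\Z[1/q])$ contains a principal congruence subgroup, see \cite{Me,S1}.

Suppose that $M\cap\alpha_qM\ne F$. This intersection contains a Galois extension of $F$ with a simple
group $Q$, and that extension descends both to $F_n$ and to $\alpha_qF_n$. We obtain two branched
$Q$-coverings of $\Ga_1\backslash\HH$ and $\Ga_2\backslash\HH$. They stay connected over every congruence
covering, and they become isomorphic over $\Ga'\backslash\HH$ for a normal congruence subgroup
$\Ga'\subset\Ga_{12}$.

The two branch loci have the same preimage in $\HH$. It is a closed discrete set invariant under $\Ga$,
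in particular under all translations by $n/q^i$. Hence it is empty. So the coverings are given by
homomorphisms $\phi_i:\Ga_i\to Q$, which are surjective on every congruence subgroup and agree on $\Ga'$.
For $\ga\in\Ga_{12}$, the elements $\phi_1(\ga)$ and $\phi_2(\ga)$ act in the same way by conjugation on
$\phi_1(\Ga')=Q$. Thus $\psi=\phi_2^{-1}\phi_1$ is a homomorphism from $\Ga_{12}/\Ga'$ to the center of $Q$.

We claim that $\psi=1$ after $n$ is replaced by a multiple prime to $q$. We may assume that $Q$ is cyclic,
of prime order different from $q$. After such a replacement $\psi(\ga)$ depends only on the image of $\ga$
in $SL_2(\Z_q)$, and hence only on its lower right entry modulo $q$. So $\psi$ is a character of $\FF_q^\times$.

The two cyclic \'etale coverings of $Y(n)$ have degree prime to $q$. By the specialization theorem
\cite[XIII]{SGA}, they extend to \'etale coverings of $Y(n)$ over the ring of integers $B$ of a finite
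extension of $\widehat{\Q}_q^{\,\rm nr}$. Consider the model of $\Ga_{12}\backslash\HH$ over $B$ which classifies elliptic
curves with a level $n$ structure and a subgroup scheme $C$ of order $q$. Pulling back by its two projections to
$Y(n)$, we extend the covering $\psi$ to an \'etale covering of the whole model.

On the open part where the Cartier dual of $C$ is \'etale, the generators of this dual form an \'etale
$\FF_q^\times$-torsor, which gives a second extension of $\psi$. This open part is smooth over $B$, hence normal.
So the two extensions are isomorphic on it, after $B$ is enlarged. The special fiber of the torsor is the
Igusa covering of the ordinary locus of $Y(n)$. We conclude that the quotient of the Igusa covering
defined by $\psi$ is unramified at the supersingular points. But the Igusa covering is obtained by extracting
a root of degree $q-1$ of the Hasse invariant, whose zeros are simple. It is totally ramified at these points,
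see \cite[Chapter 12]{KM}. Hence $\psi=1$.

Now $\phi_1$ and $\phi_2$ define a homomorphism $\Ga\to Q$. Its kernel contains a congruence subgroup.
This contradicts the surjectivity of $\phi_1$ on congruence subgroups.
\end{proof}

\subsection{Fiber products over $\Qb$}
\label{sec prod}

We return to the notation of Section \ref{sec cov} and assume from now on that $V^G=0$. In particular $G\neq 1$.

Choose $N$ divisible by $6|G|$ and a Galois number field $k$ containing $e^{2\pi i/N}$ such that
$\E\cap F\subset k(Y(N))$. Replace $\E$ by its compositum with $k(Y(N))$. This does not change $G$.
Replace $b$ by its product with $N$ and the discriminant of $k$. This changes the sum of $t(u)$ over $S_p$ by $O(1)$.
So we may assume that
\[
\E\cap F=k(Y(N)).
\]
Then $X=W/G$ is the preimage of $U$ in the curve $Y(N)$ over $\OO_k$. Its points are pairs $(E,\beta)$,
where $\beta$ is a basis of $E[N]$ with a fixed value of the Weil pairing.

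A prime is called {\it admissible} if it splits completely in $k$. Such a prime is congruent to $1$ modulo $N$.
Let $m$ be a product of distinct admissible primes. Put
\[
b_m(j)=\prod_{d\mid m}\operatorname{Res}_{j'}\big(\Phi_d(j,j'),\,b(j')\big)\ \in\ \Z[j],
\]
where $\Phi_d$ is the modular polynomial. Let $X_m$ be the scheme over $\OO_k[1/m]$ of triples $(E,\beta,C)$,
where $C$ is a cyclic subgroup of order $m$ and $b_m(j(E))$ is invertible. For $d\mid m$ define
\[
\pi_d:X_m\to X,\qquad(E,\beta,C)\mapsto(E/C[d],\ \text{image of }\beta).
\]
Since $d\equiv1 \pmod N$, this map is well defined and is given on $\HH$ by $\tau\mapsto d\tau$.
Let $W_m$ be the fiber product over $X_m$ of the coverings $\pi_d^*W$, $d\mid m$. It is a torsor under the group
$G^{(m)}=\prod_{d\mid m}G$.

\begin{cor}
\label{cor conn}
The generic fiber of $W_m$ is a geometrically connected curve over $k$.
\end{cor}

\begin{proof}
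Let $M_m$ be the compositum of the fields $\alpha_d(\E F)$, $d\mid m$. We must show that
$[M_m:F]=|G^{(m)}|$. We prove by induction that this holds and that $M_m$ has level $Nm$.
This is clear for $m=1$. For an admissible $q\nmid m$ we have $M_{mq}=M_m\cdot\alpha_qM_m$, and
Theorem \ref{thm two} gives $[M_{mq}:F]=[M_m:F]^2$. Both factors have level $Nmq$, because
$\alpha_qF_{Nm}\subset F_{Nmq}$. They are linearly disjoint, so their compositum has level $Nmq$ too.
\end{proof}

\subsection{Fiber products over $\FF_\ell$}

\begin{lem}
\label{lem weil}
There is an absolute constant $c$ such that $\deg b_m=O(m^c)$ and the following holds for all but $O(m^c)$
primes $\ell$. The polynomial $mb_m$ is nonzero modulo $\ell$. For every prime of $k$ with residue field
$\FF_\ell$ and every union $\Om\subset G^{(m)}$ of conjugacy classes, the number of points of $X_m(\FF_\ell)$
with Frobenius class in $\Om$ is at most
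\[
\frac{|\Om|}{|G^{(m)}|}\Big(\ell+O\big(m^c\,|G^{(m)}|\sqrt\ell\,\big)\Big).
\]
\end{lem}

\begin{proof}
The degree and the logarithmic height of $\Phi_d$ are $O(d^2)$, see \cite{Co}. So those of $b_m$ are $O(m^3)$.
Exclude the primes dividing $m$, the leading coefficient of $b_m$, or the discriminant of the product of
its distinct nonconstant irreducible factors. Their number is bounded by a constant times a power of $m$.

For the other $\ell$, the scheme $W_m$ is a finite \'etale covering of the complement of a divisor in $\mathbb P^1$
which is \'etale over $\Z_\ell$. By Abhyankar's lemma \cite[XIII]{SGA}, it has a smooth proper compactification
over $\Z_\ell$. By Corollary \ref{cor conn}, the special fiber is geometrically connected. Its genus is
$O(m^5|G^{(m)}|)$ by the Hurwitz formula.

For $\ga\in G^{(m)}$, the points of $W_m(\overline\FF_\ell)$ on which Frobenius acts as $\ga$ are the
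rational points of a twist of this curve. Apply Weil's estimate, sum over $\ga\in\Om$, and divide by $|G^{(m)}|$.
\end{proof}

\section{Fibers over CM points}
\label{3}

In this section we assume GRH. We use it in the following form, see \cite{LO} and \cite[Th\'eor\`eme 4]{S3}.
Let $L/L_0$ be a Galois extension of number fields, let $d_L$ be the discriminant of $L$, and let $\Om$ be a union of
conjugacy classes of $\Gal(L/L_0)$. Then the number of unramified primes of $L_0$ of norm at most $y$ with Frobenius
class in $\Om$ equals
\begin{equation}
\label{cheb}
\frac{|\Om|}{[L:L_0]}\Big(\Li(y)+O\big(y^{1/2}(\log|d_L|+[L:\Q]\log y)\big)\Big),
\end{equation}
with an absolute constant.

\subsection{Fields of definition}

We recall some facts on complex multiplication, see \cite{La,Sh}. Let $\OO$ be the quadratic order of
discriminant $D<-4$, not necessarily maximal, and let $K$ be its field of fractions. Let $\CC_D$ be the set of
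$j$-invariants of curves over $\Qb$ with endomorphism ring $\OO$. These are algebraic integers, and their number is
\[
h=h(D)\ll|D|^{1/2}\log|D|.
\]
The group $\Pic\OO$ acts simply transitively on $\CC_D$ by $\fa\cdot j(E)=j(E/E[\fa])$. Each $x\in\CC_D$
generates over $K$ the ring class field $H$, and this action is the action of $\Gal(H/K)=\Pic\OO$. The field
$H$ is Galois over $\Q$ and is unramified outside $D$. If $\si\in\Gal(\Qb/\Q)$ is nontrivial on $K$, then
\begin{equation}
\label{dih}
\si^2x=x,\qquad\si(\fa x)=\fa^{-1}\si x .
\end{equation}

There are only finitely many $D$ for which $b$ vanishes on $\CC_D$, and we leave them aside. The field
generated over $K$ by a point of $Y(N)$ above $x$ is abelian over $K$, so it does not depend on $x\in\CC_D$.
Let $H'$ be its compositum with $k$. Then $H'$ is Galois over $\Q$, we have $[H':H]=O(1)$, and all points of $X$
above $\CC_D$ are rational over $H'$.

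Let $L_x$ be the field generated over $H'$ by the points of $W$ above $x$. Any one of these points generates it.
The group $\Gal(L_x/H')$ embeds in $G$, and $\si L_x=L_{\si x}$ for all $\si\in\Gal(\Qb/\Q)$.
A family $x_1,\dots,x_i\in\CC_D$ is called {\it free} if
\[
[L_{x_1}\cdots L_{x_i}:H']=|G|^i .
\]
A subfamily of a free family is free, and so is a translate of a free family by $\Pic\OO$.

\begin{lem}
\label{lem disc}
The integer $B_D=\prod_{x\in\CC_D}b(x)$ satisfies $\log|B_D|\ll|D|^{1/2+\eps}$. If $L$ is $H'$ or a compositum
of at most four fields $L_x$, then $[L:\Q]+\log|d_L|\ll|D|^{1/2+\eps}$.
\end{lem}

\begin{proof}
If $x$ corresponds to a reduced quadratic form with first coefficient $a\le|D|^{1/2}$, then
$\log(1+|x|)\ll|D|^{1/2}/a$. The number of such forms with a given $a$ is $O(a^\eps f)$, where $f^2$ is the largest
square dividing both $4a$ and $D$. Summing over $a$ and $f$ gives the first estimate.

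Let $L=L_{x_1}\cdots L_{x_4}$. The extension $L/H$ is Galois of bounded degree. It is unramified outside
$b(x_1)\cdots b(x_4)$, since $W$ is \'etale over $U$. At a prime $v$ with ramification index $e$ the exponent of the
different is at most $e-1+v(e)$. Hence the different of $L/H$ divides $[L:H]\,b(x_1)\cdots b(x_4)$, and the
different of $H/\Q$ divides $2hD$. Taking norms gives the second estimate for $L$, and hence for its subfields.
\end{proof}

\subsection{Case of split primes}
\label{sec split}

Let $T$ be large, let $\eta>0$ be small and fixed, and put $R=T^\eta$. For $|D|\le T$ let $\QQ_D$ be the set of
admissible primes $q\in(R/2,R]$ with $\big(\frac Dq\big)=1$. Formula \eqref{cheb} for the field $kK$ gives
\begin{equation}
\label{many}
|\QQ_D|\gg R/\log R .
\end{equation}
We call $D$ {\it good} if $B_D\ne0$ and, for any prime ideals $\fq_1,\dots,\fq_4$ of $\OO$ above four distinct
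primes of $\QQ_D$, the sixteen points
\begin{equation}
\label{16}
\fa x,\qquad\fa\mid\fq_1\fq_2\fq_3\fq_4,
\end{equation}
form a free family. This condition does not depend on $x\in\CC_D$.

\begin{thm}
\label{thm good}
If $\eta$ is small enough, then all but $O(T^{1-\eta})$ discriminants with $|D|\le T$ are good.
\end{thm}

\begin{rem}
This is a form of Hilbert's irreducibility theorem. As in the proof of that theorem by reduction modulo primes,
see \cite{Fr}, we combine Weil's estimate with the fact that the conjugates of a proper subgroup do not
cover a finite group.
\end{rem}

\begin{proof}
Put $g=|G|^{16}$. Let $e$ be the largest integer with $g^{2^e}\le T^{1/4}$. Then $e=O(\log\log T)$ and
\begin{equation}
\label{kappa}
(1-1/g)^{2^e}\le T^{-\kappa},\qquad\kappa=\frac1{8g\log g}.
\end{equation}
Choose $\eta\le\min(\kappa/8,\,1/(20c))$, where $c$ is the constant of Lemma \ref{lem weil}.

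Suppose that $B_D\ne0$ and that a family \eqref{16} is not free. Put $\fm_0=\fq_1\cdots\fq_4$.
By \eqref{cheb} there are $e$ distinct admissible primes $l_i\le(\log T)^3$ with $\big(\frac D{l_i}\big)=1$.
Choose a prime ideal $\fl_i$ of $\OO$ above each of them. Put $\fn=\fl_1\cdots\fl_e$, and let $m$ be the
norm of $\fm=\fm_0\fn$. For large $T$ we have
\[
m\le T^{5\eta},\qquad m^c\le T^{1/4},\qquad|G^{(m)}|=g^{2^e}\le T^{1/4}.
\]

Let $(E,\beta)\in X(H')$ be a point above $x$. For $\fa\mid\fm$ let $z_\fa\in X(H')$ be the curve $E/E[\fa]$
with the image of $\beta$. For $\fb\mid\fn$, the product of the fibers of $W$ over the sixteen points
$z_{\fa\fb}$, $\fa\mid\fm_0$, is a $G^{16}$-torsor. The group $\Gal(\Qb/H')$ acts on it through a subgroup
$\Delta_\fb\subset G^{16}$, defined up to conjugation. By assumption, $\Delta_\OO$ is a proper subgroup.

All the subgroups $\Delta_\fb$ are conjugate. Indeed, let $\si_i\in\Gal(\Qb/K)$ be a Frobenius element at $\fl_i$.
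By the main theorem of complex multiplication \cite[Theorem 5.4]{Sh}, it sends any pair $(E',\beta')$ with
$j(E')\in\CC_D$ to the curve $E'/E'[\fl_i]$ with the image of $\beta'$. So a product of the $\si_i$ sends $z_\fa$ to
$z_{\fa\fb}$ for all $\fa\mid\fm_0$. This product is trivial on $k$, commutes with the action of $G$, and
normalizes $\Gal(\Qb/H')$. This proves the claim.

Let $\Om_0\subsetneq G^{16}$ be the union of the conjugates of $\Delta_\OO$, and put
$\Om=\Om_0^{2^e}\subset G^{(m)}$. By \eqref{kappa}, we have $|\Om|\le T^{-\kappa}|G^{(m)}|$.
Call $(m,\Om_0)$ the {\it type} of $D$. It determines $\Om$, since the $q_i$ are the four largest prime factors of $m$.
There are $O(T^{5\eta})$ types.

To count the discriminants of a given type, we attach to $D$ all pairs $(\ell,u)$ of the following form.
The prime $\ell\le Z=T^{1+\eta}$ does not divide $D$ and splits completely in $H'$, and $u\in\FF_\ell$ is the
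reduction of $x$ at some prime of $H'$ above $\ell$. By \eqref{cheb} and Lemma \ref{lem disc}, there are
$\gg Z/(h\log Z)$ such primes. By Deuring's theorems \cite[Chapter 13]{La}, each of them gives $h$ distinct
values of $u$, and these are invariants of ordinary curves with endomorphism ring $\OO$. So $D$ has
$\gg Z/\log Z$ pairs, and different discriminants have no pair in common.

The total number of pairs for which $\ell$ is excluded in Lemma \ref{lem weil}, or $b_m(u)=0$, is $O(m^cZ)$.
For any other pair, the triple $(E,\beta,E[\fm])$ reduces to a point of $X_m(\FF_\ell)$ above $u$ with
Frobenius class in $\Om$. By Lemma \ref{lem weil}, the total number of these pairs is $O(Z^2T^{-\kappa})$.
Hence the number of discriminants of a given type is
\[
\ll(m^c+ZT^{-\kappa})\log Z\ll T^{1+2\eta-\kappa}.
\]
Summing over the types gives $O(T^{1+7\eta-\kappa})=O(T^{1-\eta})$.
\end{proof}

\subsection{Case of inert primes}

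The covering $W$ and the representation $V$ define a local system on $U$. Let $V_x$ be its fiber at $x\in\CC_D$.
An element $\si\in\Gal(\Qb/\Q)$ gives linear maps $V_x\to V_{\si x}$. Let $\Sigma$ be the set of those $\si$ which are
nontrivial on $K$, with the Haar measure of total mass $1$. For $\si\in\Sigma$, formula \eqref{dih} allows us to define
\[
t_\si(x)=\tr(\si^2|V_x),\qquad\Theta(\si)=\frac1h\sum_{x\in\CC_D}t_\si(x).
\]
These numbers are at most $\dim V$ in absolute value.

\begin{lem}
\label{lem var}
If $D$ is good, then $\int_\Sigma|\Theta(\si)|^2\,d\si\ll(\log R)/R$.
\end{lem}

\begin{proof}
Choose one prime ideal of $\OO$ above each prime of $\QQ_D$, and let $\QQ$ be the set of these ideals.
The average over $\CC_D$ is invariant under translations. So the Cauchy inequality gives
\[
|\Theta(\si)|^2\le\frac1h\sum_{x}\Big|\frac1{|\QQ|}\sum_{\fq\in\QQ}t_\si(\fq x)\Big|^2 .
\]
The diagonal terms contribute $O(1/|\QQ|)$. By \eqref{many}, it is enough to prove that
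\begin{equation}
\label{off}
\int_\Sigma t_\si(\fq_1x)\,\overline{t_\si(\fq_2x)}\,d\si\ll\frac1{|\QQ|}
\qquad\text{for }\fq_1\ne\fq_2 .
\end{equation}

For $w\in\CC_D$ denote $J_w=L_{\fq_1w}L_{\fq_2w}$. Since $D$ is good, $\Gal(J_w/H')=G^2$, and the fields
$J_{\fq w}$, $\fq\in\QQ-\{\fq_1,\fq_2\}$, intersect pairwise in $H'$. The extension $J_x/H'$ has $O(1)$
intermediate fields. Therefore $J_x\cap J_{\fq w}\ne H'$ for only $O(1)$ ideals $\fq$. Averaging over $w$, we see
that the proportion of $w\in\CC_D$ with $J_x\cap J_w\ne H'$ is $O(1/|\QQ|)$.

For $\si\in\Sigma$ put $w=(\fq_1\fq_2)^{-1}\si x$. This point is uniformly distributed in $\CC_D$, and by \eqref{dih}
\[
\si(\fq_1x)=\fq_2w,\qquad\si(\fq_2x)=\fq_1w .
\]
Suppose that $J_x\cap J_w=H'$. Then the group $\Pi=\Gal(\Qb/L_{\fq_2x}J_w)$ maps onto
$\Gal(L_{\fq_1x}/H')=G$. Replacing $\si$ by $\si\nu$ with $\nu\in\Pi$ does not change $w$, and
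\[
t_{\si\nu}(\fq_2x)=t_\si(\fq_2x),\qquad t_{\si\nu}(\fq_1x)=\tr(\si^2\nu\,|\,V_{\fq_1x}).
\]
The average of the last expression over $\Pi$ is zero, because $V^G=0$. So these values of $w$ do not
contribute to \eqref{off}.
\end{proof}

Let $\big(\frac Dp\big)=-1$. The reductions $\bar x$ of the points $x\in\CC_D$ at a prime above $p$ lie in $S_p$.
They are the roots modulo $p$ of the polynomial $\prod_x(j-x)\in\Z[j]$. Put
\[
\Theta_D(p)=\frac1h\sum_{x\in\CC_D}t(\bar x).
\]

\begin{thm}
\label{thm inert}
If $D$ is good and $|D|\le T\le P$, then
\[
\sum_{p\le P,\ (\frac Dp)=-1}|\Theta_D(p)|^2\ll P^{1+\eps}\,T^{-\eta}+P^{1/2+\eps}\,T^{1/2}.
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem disc}, only $O(T^{1/2+\eps})$ primes divide $DB_D$, and we omit them. For the other $p$ we have
$\Theta_D(p)=\Theta(\si_p)$, where $\si_p\in\Sigma$ is a Frobenius element at $p$.

Let $s$ run through the $h$ elements of $\Gal(H/\Q)$ which are nontrivial on $K$. They are involutions.
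Let $H^s$ be the fixed field of $s$. For $x,y\in\CC_D$ define a function on $\Gal(\Qb/H^s)$ by
\[
\varphi_{s,x,y}(\si)=t_\si(x)\,\overline{t_\si(y)}\quad\text{if }\si|_H=s,
\qquad\varphi_{s,x,y}(\si)=0\quad\text{if }\si|_H=1 .
\]
It is a class function, since $t_{\ga\si\ga^{-1}}(x)=t_\si(\ga^{-1}x)$ and $t_\si(sx)=t_\si(x)$.
It factors through the Galois group of $L_xL_{sx}L_yL_{sy}$ over $H^s$.

Each of our primes $p$ has $h$ primes of $H$ above it. Such a prime has some $s$ as its Frobenius element, and it
lies over a prime of $H^s$ of degree one which is inert in $H$. Every prime of $H^s$ with these two properties, not
dividing $DB_D$, is obtained exactly once in this way. Hence
\[
\sum_p|\Theta_D(p)|^2=\frac1{h^3}\sum_{s,x,y}\ \sum_\fp\varphi_{s,x,y}(\Fr_\fp),
\]
where $\fp$ runs through the primes of $H^s$ of degree one and of norm at most $P$ which do not divide $DB_D$.
The number of other primes of $H^s$ of norm at most $P$ is $O(hP^{1/2+\eps})$. By \eqref{cheb} and
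Lemma \ref{lem disc}, the inner sum equals $\Li(P)$ times the mean value of $\varphi_{s,x,y}$, with an error
$O(P^{1/2+\eps}T^{1/2})$. Therefore
\[
\sum_p|\Theta_D(p)|^2=\frac{\Li(P)}2\int_\Sigma|\Theta(\si)|^2\,d\si+O(P^{1/2+\eps}\,T^{1/2}),
\]
and it remains to apply Lemma \ref{lem var}.
\end{proof}

\section{Relation of supersingular points to CM points}
\label{4}

\subsection{Number of CM liftings}

Let $p$ be large and let $T<p$. Fix a prime of $\Qb$ above $p$. For $u\in S_p$ let $n(u)$ be the number of pairs
$(D,x)$ with $4<|D|\le T$, $x\in\CC_D$ and $\bar x=u$. Only discriminants with $\big(\frac Dp\big)=-1$ occur here.
The next lemma is a standard count of points in the lattices introduced by Gross \cite{Gr}.
Finer information on the shapes of these lattices can be found in \cite{Ph}.

\begin{lem}
\label{lem lift}
We have
\[
\sum_{u\in S_p-\{0,1728\}}\Big|\,n(u)-\frac{\pi\,T^{3/2}}{3\zeta(3)\,p}\,\Big|\ll T\,p^{1/3}\log p .
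\]
\end{lem}

\begin{proof}
Let $E$ have invariant $u$. Let $\Lambda_u$ be the lattice of elements of trace zero in
$\Z+2\operatorname{End}E$, with the reduced norm as quadratic form. It has rank $3$ and covolume $2p$. Its
primitive vectors of norm $|D|$ are the images of $\sqrt D$ under the optimal embeddings of the order of
discriminant $D$ in $\operatorname{End}E$. Let $|D|<p$. By Deuring's lifting theorem, the points $x\in\CC_D$ with
$\bar x=u$ correspond bijectively to the optimal embeddings with the prescribed action on the tangent space
of $E$, that is, to the pairs $\pm v$ of such vectors. Here we use that $\operatorname{Aut}E=\{\pm1\}$.
For these facts see \cite[Section 12]{Gr} and \cite{EOY,JK}. Since $u\ne0,1728$, the norms $3$ and $4$ do not occur.
Thus $2n(u)$ is the number of primitive vectors of norm at most $T$.

Let $\mu=\mu_u$ be the least norm of a nonzero vector, and let $\mu^{1/2}=r_1\le r_2\le r_3$ be the successive
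minima. Then $r_1r_2r_3\asymp p$. For every $y>0$, the number of nonzero vectors of norm at most $y$ equals
\begin{equation}
\label{ball}
\frac{2\pi y^{3/2}}{3p}+O(y/\mu).
\end{equation}
Indeed, if $r_3^2\le y$, then a fundamental domain of diameter $O(r_3)$ gives the error $O(yr_3/p)=O(y/\mu)$.
If $r_3^2>y$, then the vectors lie in a plane, and both their number and the main term are $O(y/\mu)$.
Applying M\"obius inversion to \eqref{ball} with $y=T/i^2$, $i\ge1$, we get
\[
n(u)=\frac{\pi\,T^{3/2}}{3\zeta(3)\,p}+O(T/\mu_u).
\]
Finally, $\mu_u\ll p^{2/3}$, and $u$ is the reduction of a point of $\CC_{-\mu_u}$. So each value $\mu$ is taken by at
most $h(-\mu)\ll\mu^{1/2}\log\mu$ points $u$. Hence $\sum_u1/\mu_u\ll p^{1/3}\log p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

It is enough to estimate the part of the sum \eqref{main} with $P/2<p\le P$ for large $P$. Put $T=P^{4/5}$.
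The function $t$ is bounded and vanishes at $0$ and $1728$. By Lemma \ref{lem lift},
\[
\frac{\pi\,T^{3/2}}{3\zeta(3)\,p}\sum_{u\in S_p}t(u)=\sum_Dh(D)\,\Theta_D(p)+O(TP^{1/3+\eps}),
\]
where $4<|D|\le T$ and $\big(\frac Dp\big)=-1$. Therefore
\[
\frac1p\,\Big|\sum_{u\in S_p}t(u)\Big|\ll\frac{P^\eps}T\sum_D|\Theta_D(p)|+P^{-1/15+\eps}.
\]
Sum this inequality over $p$. By Theorem \ref{thm good}, the discriminants which are not good contribute
$O(P^{1+\eps}T^{-\eta})$. For a good $D$, the Cauchy inequality and Theorem \ref{thm inert} give
\[
\sum_p|\Theta_D(p)|\ll P^{1+\eps}\big(T^{-\eta/2}+P^{-1/20}\big).
\]
So \eqref{main} holds whenever $2\delta<\min(2\eta/5,\,1/20)$. \qed

\begin{rem}
Lemma \ref{lem lift} is useful for $T>p^{2/3}$, and Theorem \ref{thm inert} is useful for $T<p$. Thus we apply
the Chebotarev theorem to fields whose degree is typically larger than $p^{1/3}$. To replace GRH by a zero-free half-plane
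$\operatorname{Re}s>\theta$, this method would need $\theta<2/3$. The recently announced half-planes
discussed in \cite{FSW} do not reach that far.
\end{rem}

\begin{rem}
The covering is fixed while $p$ varies. The method says nothing about additive characters of $\FF_{p^2}$,
since their Artin--Schreier coverings depend on $p$.
\end{rem}

\end{document}
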